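\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\title{Prescribing nondegenerate singularities in mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

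\begin{document}

\begin{abstract}
We determine, in every dimension, the sequences of ambient surgeries that a mean curvature flow with nondegenerate singularities can perform: they are exactly the sequences of compressions along disks of dimension at least two. We also prove that every closed hypersurface in $\R^{n+1}$ can be compressed to the empty set in this way. Hence every isotopy class contains an open set of hypersurfaces whose flows have only finitely many singularities, all spherical or nondegenerate cylindrical. This is the genericity conjecture of Sun, Wang and Xue up to isotopy. The flows have almost optimal entropy. In particular, every closed hypersurface is isotopic to one with entropy below $\lambda[\bS^1]+\eps$, and for $n\leq5$ the infimum of the entropy over an isotopy class is always the entropy of a round sphere.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

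\section{Introduction}

This paper is about the topological content of mean curvature flow through singularities. A closed hypersurface of $\R^{n+1}$ disappears in finite time under the flow, and one hopes to read its topology from the singularities met on the way. Sun, Wang and Xue \cite{SWX} showed how to do this for flows $t\mapsto\bM(t)$ such that
\begin{equation}\label{star}
\text{every singularity of $\bM$ is spherical or nondegenerate cylindrical.}\tag{$\star$}
\end{equation}
They proved that such a flow is unique, that it has finitely many singularities, and that each of them acts as one surgery. Two questions decide how far this can be taken. Which isotopy classes of hypersurfaces contain an initial condition satisfying \eqref{star}? Which sequences of surgeries do these flows perform? We answer both in all dimensions.

The dumbbell shows what to expect. Just before its neck pinches, the neck is spanned by a small disk, and the singularity cuts the surface along this disk. Afterwards two spheres disappear, each together with the ball that it bounds. We record a general flow by a similar list of disks.

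Throughout, $n\geq2$, closed hypersurfaces are smooth and embedded but may be disconnected, and isotopies are ambient. For $0\leq k\leq n-1$ let
\[
\cC_{n,k}=\bS^{n-k}(\varrho)\times\R^k,\qquad \varrho=\sqrt{2(n-k)},
\]
with coordinates $(\theta,y)$. A singularity is \textbf{modeled by $\cC_{n,k}$} if the rescaled flow based at it converges, with multiplicity one, to a rotation of $\cC_{n,k}$. It is spherical if $k=0$. If $k\geq1$, it is \textbf{nondegenerate} when the rescaled flow is the graph of
\[
u(\theta,y,\tau)=\frac{\varrho}{4\tau}\,(|y|^2-2k)+o(1/\tau).
\]

A \textbf{compressing disk of index $k$} for a closed hypersurface $S$ is a smoothly embedded closed disk $\Delta$ of dimension $n-k+1\geq2$ which meets $S$ exactly along $\pr\Delta$, and transversely. Thicken it to $\Delta\times\BB^k$, meeting $S$ in $\pr\Delta\times\BB^k$. The \textbf{compression} of $S$ along $\Delta$ replaces $\pr\Delta\times\BB^k$ by $\Delta\times\pr\BB^k$ and rounds the corners. The disk may lie on either side of $S$. For $k=0$ we delete the boundary of a ball. The inverse operation attaches a \textbf{$k$-handle} with core $\{0\}\times\BB^k$ and cocore $\Delta$.

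A \textbf{compression sequence} of $M$ consists of hypersurfaces $S_0=M,S_1,\dots,S_l=\emptyset$ and disks $\Delta_1,\dots,\Delta_l$ such that $S_i$ is isotopic to the compression of $S_{i-1}$ along $\Delta_i$. For example, a handle decomposition of the domain bounded by $M$, with all indices at most $n-1$, gives a compression sequence along the cocores.

Shortly before a singularity modeled by $\cC_{n,k}$, the plane through the singular point orthogonal to the $\R^k$ factor contains a small compressing disk of index $k$. We call it the \textbf{cross-section}. By \cite[Theorem 1.1]{SWX}, the cross-sections of a flow satisfying \eqref{star} form a compression sequence. We say that the flow \textbf{realizes} a given sequence $(S_i,\Delta_i)$ if it satisfies \eqref{star}, has exactly $l$ singularities, at distinct times, and shortly before the $i$-th of them the pair (time slice, cross-section) is isotopic to $(S_{i-1},\Delta_i)$. We write $\lambda$ for the Colding--Minicozzi entropy \cite{CM12}.

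\begin{theorem}\label{thm:main}
Let $M\subset\R^{n+1}$ be a nonempty closed hypersurface.
\begin{enumerate}
\item\label{m:exist} \textup{(compressibility)} $M$ has a compression sequence.
\end{enumerate}
Moreover, fix $\eps>0$ and any compression sequence of $M$, and let $k$ be its largest index. Then $M$ is isotopic to a hypersurface $M'$ with the following properties.
\begin{enumerate}[resume]
\item\label{m:real} \textup{(realization)} The mean curvature flow of $M'$ realizes the sequence.
\item\label{m:stab} \textup{(stability)} So does the flow of every hypersurface that is sufficiently $C^\infty$-close to $M'$.
\item\label{m:ent} \textup{(entropy)} $\lambda[M']<\lambda[\bS^{n-k}]+\eps$.
\item\label{m:conv} \textup{(convexity)} If the sequence comes from a handle decomposition of the domain bounded by $M$, then $M'$ is strictly $(k+1)$-convex.
\end{enumerate}
\end{theorem}

Here strictly $p$-convex means that the $p$ smallest principal curvatures have positive sum. Item \ref{m:ent} is optimal, because a singularity modeled by $\cC_{n,k}$ has Gaussian density $\lambda[\bS^{n-k}]$.

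\begin{remark}
For $n=2$, item \ref{m:exist} goes back to Alexander \cite{Ale} and Fox \cite{Fox}. That thin handles can be attached preserving mean convexity or $p$-convexity is due to Lawson--Michelsohn \cite{LM} and Sha \cite{Sha}, in analogy with the surgery of Gromov--Lawson \cite{GL}; these works do not concern the flow. Chen \cite{Che} prescribes finite first singular sets in $\R^3$, and Diederen \cite{Die} shows that topological complexity can increase along the flow. The formation and stability of a nondegenerate singularity are studied by Sun--Xue \cite{SX2} and Choi--Daskalopoulos--\v Se\v sum \cite{CDS}. In the direction opposite to ours, Bamler--Schulze--Wang \cite{BSW} extract a Morse function from any flow with only cylindrical and spherical singularities.
\end{remark}

\subsection{Why isotopy classes?}
Sun, Wang and Xue conjectured that \eqref{star} holds for generic initial data \cite[Conjecture 1.4]{SWX}, sharpening conjectures of Huisken and Ilmanen. Their topological applications are stated under \eqref{star}. After work of Sz\'ekelyhidi \cite{Sze}, Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} proved that \eqref{star} can be achieved by a small perturbation once all singularities are multiplicity one spheres and cylinders. This settles the conjecture for mean convex hypersurfaces, for surfaces in $\R^3$ by \cite{CCMS1,CCS,BK}, and for hypersurfaces of low entropy up to $\R^6$ by \cite{CCMS2,CMS}. To our knowledge it is open in general dimension.

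For topological applications one is free to move the initial hypersurface by any isotopy. With this freedom, no restriction on dimension, curvature or entropy is needed.

\begin{corollary}\label{cor:isotopy}
Every isotopy class of closed hypersurfaces in $\R^{n+1}$ contains a nonempty $C^\infty$-open set of hypersurfaces whose flows satisfy \eqref{star}.
\end{corollary}

Thus every isotopy invariant consequence of the conjecture in $\R^{n+1}$ is true. For instance, by taking the traces of the compressions, every closed hypersurface bounds a hypersurface of $\R^{n+1}\times[0,\infty)$ on which time is a Morse function with all indices at least $2$; compare \cite[Corollaries 1.3 and 1.6]{SWX}. Our isotopy is not small, and we do not prove the conjecture itself.

\subsection{Topological implications}
Recall from \cite{Sto} that
\[
\sqrt2<\lambda[\bS^n]<\dots<\lambda[\bS^2]<\lambda[\bS^1]=\sqrt{2\pi/e}\approx1.52 .
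\]
Let $\lambda_*(M)$ be the infimum of the entropy over the isotopy class of $M$. Let $k(M)\leq n-1$ be the least possible value of the largest index in a compression sequence of $M$. The first is an analogue of the Yamabe invariant, and item \ref{m:ent} plays the role of the surgery formula of Ammann--Dahl--Humbert \cite{ADH}. For the entropy the outcome is rigid.

\begin{corollary}[Quantization of entropy]\label{cor:entropy}
For every nonempty closed hypersurface $M\subset\R^{n+1}$,
\[
\lambda_*(M)\leq\lambda[\bS^{n-k(M)}]\leq\sqrt{2\pi/e}.
\]
If $n\leq5$, then $\lambda_*(M)=\lambda[\bS^{n-k(M)}]$.
\end{corollary}

\begin{proof}
The inequality is Theorem \ref{thm:main}. Suppose that $n\leq5$ and that some $M'$ in the isotopy class has $\lambda[M']<\lambda[\bS^{n-k(M)}]$. For $n\leq5$ and entropy below $\lambda[\bS^1]$, an arbitrarily small perturbation has only multiplicity one spherical and cylindrical singularities \cite{CCMS2,CMS}. By \cite{DHS}, a further one satisfies \eqref{star}. The strict entropy bound persists. By Huisken's monotonicity formula, the resulting compression sequence has all indices less than $k(M)$, a contradiction.
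\end{proof}

The smooth Schoenflies conjecture says that every embedded $3$-sphere in $\R^4$ is isotopic to a round one. It was proved for entropy at most $\lambda[\bS^2]$ in \cite{BW,CCMS2}, and for entropy at most $\lambda[\bS^1]$ by Daniels-Holgate \cite{DH}. By Corollary \ref{cor:entropy}, any further improvement of the threshold is the whole conjecture.

\begin{corollary}
The smooth Schoenflies conjecture in $\R^4$ holds if and only if, for some $\eps>0$, it holds for spheres of entropy less than $\lambda[\bS^1]+\eps$.
\end{corollary}

For surfaces the genus does not increase along the flow \cite{Whi95}. In higher dimensions no nonconstant isotopy invariant of nonempty hypersurfaces is monotone, even along stable flows satisfying \eqref{star}.

\begin{corollary}
Let $n\geq3$, and let $M_1,\dots,M_j\subset\R^{n+1}$ be any nonempty closed hypersurfaces. There is a nonempty open set of initial conditions whose flows satisfy \eqref{star} and pass through hypersurfaces isotopic to $M_1,\dots,M_j$, in this order.
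\end{corollary}

\begin{proof}
The last nonempty term of a compression sequence bounds a ball. By Theorem \ref{thm:main} it is therefore enough to compress a round sphere to a given hypersurface $\pr\Omega$. Take a handle decomposition of $\Omega$ ordered by index, and let $\Omega_1$ be the union of the $0$- and $1$-handles. Graphs are unknotted in dimension $n+1\geq4$, so $\Omega_1$ becomes a ball after attaching ambient $1$- and $2$-handles. Undoing these compresses a round sphere to $\pr\Omega_1$, since $2\leq n-1$. The cores of the remaining handles of $\Omega$ have dimension at least $2$, and compressing along them gives $\pr\Omega$.
\end{proof}

Finally, the lower bound on the number of singularities in \cite[Corollary 1.8]{SWX} is attained.

\begin{corollary}
Let $n\geq5$, and let $\Omega\subset\R^{n+1}$ be a compact domain with torsion-free homology such that $\Omega$ and $\pr\Omega$ are connected and simply connected. Then $\Omega$ is isotopic to a mean convex domain whose flow satisfies \eqref{star} and has exactly $b_k(\Omega)=b_{n-k+1}(\Omega,\pr\Omega)$ singularities modeled by $\cC_{n,k}$, for each $k$.
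\end{corollary}

\begin{proof}
By Smale \cite{Sma}, $\Omega$ has a handle decomposition with $b_k(\Omega)$ handles of index $k$. Here $b_n=b_{n+1}=0$. Apply items \ref{m:real} and \ref{m:conv}.
\end{proof}

\subsection{Main idea of the proof}

\subsubsection{Building the flow backwards}
Suppose that the flow of $M$ realizes all of the sequence except its first step. We attach to $M$ a very thin handle. It disappears almost at once, and then the flow is close to that of $M$. The difficulty is that the handle is long, curved and without symmetry, and the flow could break it in many places. We must show that exactly one singularity forms.

\subsubsection{Reading singularities from the initial data}
The rescaled flow based at a singular point cannot carry unstable modes. We prove a quantitative form of this: if a slice is $b$-close to a cylinder, then its unstable part is at most $Cb^{1.98}$ (Lemma \ref{lem:key}). This uses the decay order of \cite{SWX} and a classification theorem of Bamler--Lai \cite{BL}. The gradient of the radius of the handle is an unstable mode. So singularities can form only near the one point where the handle is thinnest. There the quadratic mode is positive definite, which gives nondegeneracy and uniqueness.

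Near its foot the handle opens so slowly that it looks like a round cone or cylinder at each scale. The cones have smooth flows, and their entropy is at most that of the cylinder.

\subsubsection{Compressing an arbitrary hypersurface}
We replace the enclosed domain by a cubical complex and slice it by parallel $2$-planes. Among all components of all slices and of their complements, we remove one that encloses the fewest cells. This is always a compression, and it lowers the number of components. The argument is a version of the innermost disk argument of \cite{Ale}. The ordering by size is that of the grain filter in image processing \cite{CaM}.

\subsection{Organization of the paper}
Section \ref{S:pre} fixes notation and states the results that we quote. Section \ref{S:dyn} studies the rescaled flow based at a singular point. Section \ref{S:handle} constructs the handle and determines its flow. Section \ref{S:comp} proves compressibility, and Section \ref{S:proof} finishes the proof of Theorem \ref{thm:main}. The appendix bounds the entropy of a cone.

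\section{Preliminary}\label{S:pre}

\subsection{Graphs over cylinders}
Fix $1\leq k\leq n-1$. Write $X=(x,y)\in\R^{n-k+1}\times\R^k$ and $Q_R=\BB_R^{n-k+1}\times\BB_R^k$. The norm $\|\cdot\|$ is that of $L^2(\cC_{n,k},e^{-|X|^2/4})$. Functions defined on part of the cylinder are extended by zero. The graph $|x|=\varrho+u(\theta,y,\tau)$ moves by rescaled mean curvature flow when
\begin{equation}\label{eq:graph}
\pr_\tau u=Lu+\cQ(u),\qquad L=\Delta-\tfrac12\langle y,\nabla_y\,\cdot\,\rangle+1 .
\end{equation}
Here $\cQ$ is a smooth function of $(u,\nabla u,\nabla^2u)$ which vanishes to second order and does not depend explicitly on $y$. If $u$ is independent of $\theta$, the quadratic part of $\cQ(u)$ is $-u^2/(2\varrho)$.

Let $\Pi_-,\Pi_0,\Pi_+$ be the projections onto the negative, zero and positive eigenspaces of $-L$; see \cite[Section 2.1]{SWX}. The negative, or \emph{unstable}, modes are $1,\theta_i,y_j$, with eigenvalues at most $-1/2$. The positive eigenvalues are at least $1/n$. The kernel is spanned by the functions $\theta_iy_j$ and the \emph{quadratic modes}
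\[
q_A(y)=\langle Ay,y\rangle-2\tr A,\qquad A\text{ a symmetric $k\times k$ matrix}.
\]
The product formula for Hermite polynomials gives
\begin{equation}\label{eq:square}
\Pi_0(q_A^2)=8q_{A^2}.
\end{equation}

Let $\Sigma$ be the graph of a $C^1$-small function $u$. If $x_0$ and $\alpha-1$ are small, then $\alpha(\Sigma-(x_0,y_0))$ is the graph of
\begin{equation}\label{eq:move}
\alpha u(\theta,y_0+y/\alpha)+\varrho(\alpha-1)-\alpha\langle x_0,\theta\rangle/\varrho+O\big(|x_0|(|x_0|+\|u\|_{C^1})\big);
\end{equation}
see \cite[Lemma B.1]{SWX}. Similarly, the small rotation generated by a linear map $B:\R^k\to\R^{n-k+1}$ changes $u$ on $Q_R$ by
\begin{equation}\label{eq:rotate}
\langle\theta,By\rangle/\varrho+O\big(R^2|B|(|B|+\|u\|_{C^1})\big).
\end{equation}

\subsection{Weak flows}
A \emph{flow} is a unit-regular, cyclic mod $2$, integral Brakke flow. In Sections \ref{S:dyn} and \ref{S:handle} all flows have entropy at most $1.9$. The rescaled flow based at $(X_0,t_0)$ is $\cM(\tau)=e^{\tau/2}(\bM(t_0-e^{-\tau})-X_0)$. We use the following standard facts \cite{Ilm,Whi05,SW}.

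Every closed hypersurface is the initial condition of a flow, which is classical up to its first singular time. The class of flows with a given entropy bound is compact. Convergence is smooth near regular points of the limit, so a limit of singular points has density greater than one. Where the initial slices converge smoothly, the flows do so up to the initial time, by pseudolocality. Supports obey the avoidance principle.

If a flow of entropy at most $1.9$ is supported in a connected smooth flow, then it is either empty or equal to that flow. This applies at positive times when the initial measure is carried by a round cylinder, until the cylinder vanishes. It also applies when the initial measure is carried by an entire Lipschitz graph: use the vertical translates of the smooth solution of \cite{EH} as barriers.

\subsection{Flows near cylinders}
Following \cite{SWX}, put
\[
\bd(\Sigma)^2=\int_\Sigma\overline{\dist}(X)^2e^{-|X|^2/4}.
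\]
Here $|\overline{\dist}|$ is comparable to $\min\{\dist(\cdot,\cC_{n,k}),1\}$, and equals the distance when that is at most $1/2$. We abbreviate $\bd(\tau)=\bd(\cM(\tau))$. We quote four results.

\begin{enumerate}[label={\normalfont(F\arabic*)}]
\item\label{F:growth} For every rescaled flow and $s\geq0$, we have $\bd(\tau+s)\leq Ce^{Ks}\bd(\tau)$, with $C,K$ depending only on $n$ \cite[Corollary 3.3]{SWX}.
\item\label{F:order} There is $\delta(n)>0$ with the following property. Let $\cM$ have entropy at most $1.9$ and be based at a point of the support. If $\bd\leq\delta$ on $[\tau,\tau+2]$ and $\bd(\tau+1)\geq e^{1/4}\bd(\tau)>0$, then $\bd(\tau+2)\geq e^{1/4}\bd(\tau+1)$ \cite[Corollary 3.7 and Remark 3.8]{SWX}.
\item\label{F:ancient} An ancient flow whose rescaled flow converges to the multiplicity one cylinder $\cC_{n,k}$ exponentially fast as $\tau\to-\infty$ is a round shrinking cylinder, or the product of $\R^{k-1}$ with a bowl soliton \cite[Section 1.3]{BL}.
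\item\label{F:normal} If one tangent flow at a point is a multiplicity one rotation of $\cC_{n,k}$, then the rescaled flow converges to it \cite{CM15}. After a rotation, $\bd(\tau)=O(1/\tau)$, and $\cM(\tau)$ is on large cubes the graph of $u$ with $\|u-\frac{\varrho}{4\tau}q_P\|=o(1/\tau)$. Here $P$ is an orthogonal projection of $\R^k$ \cite{SX1}, \cite[Theorem 2.5]{SWX}. Nondegeneracy means that $P=I$.
\end{enumerate}

\subsection{Use of constants}
In Section \ref{S:dyn}, constants $c,C$ and the meaning of ``small'' depend only on $n$. In Section \ref{S:handle} they may also depend on the given hypersurface and disk, but not on the parameter $\eta$. The decimal exponents are chosen for convenience.

\section{The rescaled flow based at a singular point}\label{S:dyn}

\subsection{Absence of unstable modes}

\begin{lemma}\label{lem:nogrowth}
If $\cM$ is based at a singular point and $\bd(\tau)$ is small, then $\bd(\tau+1)\leq e^{1/4}\bd(\tau)$.
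\end{lemma}

\begin{proof}
Otherwise there are such flows $\cM_i$ with $\bd_i(0)\to0$ and $\bd_i(1)>e^{1/4}\bd_i(0)$. By \ref{F:growth}, $\bd_i(0)>0$, and we can fix $\delta'>0$ such that $\bd(\tau)\leq\delta'$ implies $\bd\leq\delta$ on $[\tau,\tau+2]$. By \ref{F:order}, $\bd_i$ grows by the factor $e^{1/4}$ at each integer step, up to the first integer $l_i$ with $\bd_i(l_i)>\delta'$. By \ref{F:growth}, $l_i\to\infty$ and
\[
\bd_i(l_i+\tau)\leq Ce^{\tau/4}\qquad\text{for }-l_i\leq\tau\leq0 .
\]
A subsequence of $\cM_i(l_i+\cdot)$ converges to the rescaled flow of an ancient flow which has density greater than one at the origin of spacetime. In particular its Gaussian area is at least one, so it tends to $\cC_{n,k}$ with multiplicity one as $\tau\to-\infty$. Now \ref{F:ancient} applies. A bowl has no point of density greater than one. A shrinking cylinder has such points only on its axis at the extinction time. So the limit is the static rescaled flow $\cC_{n,k}$. The entropy bound controls the tails of the integrals, so $\bd_i(l_i)\to0$. This is a contradiction.
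\end{proof}

\begin{definition}
A time slice is \textbf{$b$-cylindrical} if in $Q_{|\log b|}$ it consists of regular points and is the graph over $\cC_{n,k}$ of a function $u$ with $\|u\|_{C^{4,1/2}}\leq b$.
\end{definition}

This condition becomes weaker as $b$ increases. The Gaussian mass outside $Q_{c|\log b|}$ is smaller than any power of $b$, and we use this without comment. The next lemma uses the translation argument of \cite{SWX2}.

\begin{lemma}\label{lem:graph}
Let $\cM$ be based at a point of the support and defined for $\tau\geq0$. Let $b$ be small, $R=|\log b|$ and $s=3\log R$.
\begin{enumerate}
\item If $\bd(0)\leq Rb$, then $\cM(s)$ is $b^{0.995}$-cylindrical.
\item If $\cM(0)$ is $b$-cylindrical, then $\cM(\tau)$ is $b^{0.995}$-cylindrical for $0\leq\tau\leq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y_0\in\R^k$, the family $\cM^{y_0}(\tau)=\cM(\tau)-(0,e^{\tau/2}y_0)$ is again a rescaled flow. Let $|y_0|\leq1$ in case (i), and $|y_0|\leq0.995R$ in case (ii). Then $\bd(\cM^{y_0}(0))\leq b^{0.999}$. This is clear in case (ii). In case (i), the shifted Gaussian is at most $e^{R^{2/3}}$ times the original one on $\{|X|\leq R^{2/3}\}$, and the remaining region contributes $O(b^{10})$. By \ref{F:growth},
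\[
\bd(\cM^{y_0}(\tau))\leq b^{0.998}\qquad\text{for }0\leq\tau\leq s+1 .
\]

By compactness, for $1/2\leq\tau\leq s$ the slice $\cM^{y_0}(\tau)$ is in $Q_{20n}$ either empty or a smooth small graph over the cylinder. Which alternative holds is locally constant in $(y_0,\tau)$. For $y_0=0$ it is the second, because the Gaussian area is at least one. So the second always holds, and in case (ii) it holds down to $\tau=0$. We may regard \eqref{eq:graph} as a homogeneous linear equation with controlled coefficients. Local parabolic estimates then bound the $C^{4,1/2}$ norm of the graph in $Q_{10n}$ by $Cb^{0.998}$, for $1\leq\tau\leq s$ in case (i) and for $0\leq\tau\leq s$ in case (ii). At the times in question, the points $e^{\tau/2}y_0$ cover $\{|y|\leq0.995R\}$.

It remains to exclude points of the support with $10n\leq|x|\leq0.995R$ at those times. In the unrescaled flow, such a point is $(x',y_0,t)$ with $|x'|\geq10n\sqrt{-t}$. If $|x'|\leq5n$, rescale about $(0,y_0,0)$ so that $|x'|=10n$. At that scale $\bd$ has been small for a unit of rescaled time. By compactness and avoidance, the support stays near the shrinking cylinder up to $t=0$, so it misses the point. The case $|x'|>5n$ occurs only in (ii). There the point is enclosed by a shrinking sphere that starts disjoint from the initial slice.
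\end{proof}

\begin{lemma}\label{lem:key}
Let $\cM$ be based at a singular point, and let $\cM(0)$ be $b$-cylindrical with $b$ small. Then $\cM(\tau)$ is $b^{0.99}$-cylindrical for $0\leq\tau\leq b^{-0.9}$. Let $\tilde u$ be the graphical function, cut off smoothly between $|y|=\frac12|\log b|$ and $|y|=\frac9{10}|\log b|$. Then on this time interval
\begin{equation}\label{eq:key}
\|\pr_\tau\tilde u-L\tilde u\|+\|\Pi_-\tilde u\|\leq Cb^{1.98}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $C_1$ with $\bd(0)+\|\tilde u(0)\|\leq C_1b$. Let $\tau_1\leq2b^{-0.9}$ be maximal such that $\bd\leq100C_1b$ on $[0,\tau_1]$. The slices are $b^{0.99}$-cylindrical on $[0,\tau_1+1]$: use Lemma \ref{lem:graph}(ii) for $\tau\leq s$, and Lemma \ref{lem:graph}(i), starting at time $\tau-s$, afterwards. So on this interval
\[
\|\pr_\tau\tilde u-L\tilde u\|\leq Cb^{1.98},\qquad \big|\bd-\|\tilde u\|\big|\leq Cb^{1.98},
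\]
and Duhamel's formula gives $\|(\Pi_0+\Pi_+)\tilde u\|\leq2C_1b$.

If $\bd(\tau_1)=100C_1b$, then $\|\Pi_-\tilde u(\tau_1)\|\geq95C_1b$. Hence
\[
\bd(\tau_1+1)\geq94e^{1/2}C_1b>e^{1/4}\bd(\tau_1),
\]
contrary to Lemma \ref{lem:nogrowth}. So $\tau_1=2b^{-0.9}$. Solving the equation for $\Pi_-\tilde u$ backwards from $\tau_1$ gives
\[
\|\Pi_-\tilde u(\tau)\|\leq Cb\,e^{-(\tau_1-\tau)/2}+Cb^{1.98}.\qedhere
\]
\end{proof}

\subsection{A criterion for nondegeneracy}
The matrix equation $A'=-\frac4\varrho A^2$ that appears below is well known in this subject; see \cite{SX1,BL}. We need its consequences with constants that do not depend on the flow.

\begin{proposition}\label{prop:pinch}
There are $\delta_0,a_0,\rho_0>0$, depending only on $n$, with the following property. Let $\cM$ be based at a singular point $p$. Suppose that $\cM(0)$ is \textbf{pinched}: for some $0<a\leq a_0$, it is $a^{0.99}$-cylindrical after a rotation, with $\|u-q_{aI}\|\leq\delta_0a$. Then
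\begin{enumerate}
\item every slice $\cM(\tau)$, $\tau\geq0$, is $a_0^{0.9}$-cylindrical after a rotation;
\item $p$ is a nondegenerate singularity modeled by $\cC_{n,k}$;
\item there is no other singular point within parabolic distance $\rho_0$ of $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: one block of time.} Let $q_A$ be the projection of $u$ onto the quadratic modes, and now write $a=|A|$ for the operator norm. For small $\delta_0$, the initial slice satisfies
\begin{equation}\label{eq:good}
A\geq\tfrac a2I,\qquad \|u-q_A\|\leq2\delta_0a,\qquad\text{the slice is $(2a)^{0.99}$-cylindrical.}
\end{equation}
We show that \eqref{eq:good} holds again, with a new matrix, after the time $T=a^{-1/2}$.

By \eqref{eq:rotate}, a rotation of size $O(\delta_0a)$ achieves $\Pi_0u=q_A+O(a^{1.9})$. After it, $\|u-q_A\|\leq3\delta_0a$ and the slice is $a^{0.98}$-cylindrical. Apply Lemma \ref{lem:key} with $b=a^{0.98}$. On $[0,T]$ the slices are $a^{0.97}$-cylindrical, and the left side of \eqref{eq:key} is at most $a^{1.93}$. Therefore $\Pi_0\tilde u$ moves by at most $a^{1.43}$, and $\|\Pi_+\tilde u\|\leq3\delta_0a\,e^{-\tau/n}+Ca^{1.93}$. So
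\begin{equation}\label{eq:block}
\|\tilde u-q_A\|\leq4\delta_0a\ \text{ on }[0,T],\qquad
\|\tilde u-q_A\|\leq a^{1.4}\ \text{ on }[a^{-0.1},T].
\end{equation}
On the second interval, interpolation with the weighted $H^4$ bound $Ca^{0.97}$ gives $\|\tilde u-q_A\|_{H^2}\leq a^{1.18}$. Together with the pointwise bound, this yields
\[
\Big\|\pr_\tau\tilde u-L\tilde u+\frac{q_A^2}{2\varrho}\Big\|\leq Ca^{1.18}a^{0.97}+Ca^{2.9}\leq a^{2.1}.
\]
The first interval $[0,a^{-0.1}]$ changes $\Pi_0\tilde u$ by at most $a^{1.83}$. By \eqref{eq:square}, the quadratic part at time $T$ is thus $q_{\hat A}$ with
\begin{equation}\label{eq:ode}
\hat A=A-\tfrac4\varrho T\big(A^2+O(a^{2.1})\big),\qquad\text{so}\qquad
\hat A^{-1}=A^{-1}+\tfrac4\varrho T\big(I+O(a^{0.1})\big).
\end{equation}
The positive definite matrices with condition number at most $2$ form a convex cone. So $\hat A$ is one of them, and $|\hat A|<a$. The other two conditions of \eqref{eq:good} at time $T$ follow from \eqref{eq:block} and Lemma \ref{lem:graph}(i).

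\emph{Step 2: iteration.} Repeating Step 1 proves (i). It produces times $\tau_j\to\infty$ and matrices $A_j$ with $cI\leq\tau_jA_j\leq CI$ for large $j$. In suitably rotated frames, $\cM(\tau_j)$ is the graph of $q_{A_j}+o(1/\tau_j)$. So \ref{F:normal} applies. Up to a symmetry of the cylinder, the frame at time $\tau_j$ differs from the limit frame by a small rotation $B_j$. Compare the two graphs on a fixed cube using \eqref{eq:rotate}. The normal form has no $\theta_iy_j$ terms, so $B_j=o(1/\tau_j)$, and $\tau_jA_j$ is asymptotic to a conjugate of $\frac\varrho4P$. Hence $P=I$, which is (ii).

\emph{Step 3: isolation.} Suppose that (iii) fails along a sequence with $a_0,\rho_0\to0$ and $\delta_0$ fixed. Rescale so that $p=(0,0)$ and the other singular point $p'=(x_0,y_0,t_0)$ is at parabolic distance one. By \eqref{eq:block}, after a rotation the slice at time $-1$ is $a^{0.97}$-cylindrical, with $\|u-q_A\|\leq5\delta_0a$, $A\geq\frac a2I$ and $a\to0$. The flows converge to the shrinking cylinder. Hence $x_0,t_0\to0$ and $|y_0|\to1$.

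Put $a'=a+|x_0|+|t_0|$. The corresponding slice of the rescaled flow based at $p'$ is given by \eqref{eq:move} with $\alpha=(1+t_0)^{-1/2}$. It is $(a')^{0.96}$-cylindrical, so by Lemma \ref{lem:key} its unstable part is $o(a')$. For $|y_0|\leq2$ and $\alpha$ near one, the unstable coefficients of $v(\theta,y_0+y/\alpha)$ are bounded by $C\|v\|$. The coefficients of $1$ and $\theta_i$ therefore give $|t_0|+|x_0|\leq Ca$, that is, $a'\leq Ca$. The coefficients of $y_j$ then give
\[
|2Ay_0|\leq C\delta_0a+o(a).
\]
Since $|2Ay_0|\geq a|y_0|$, this is impossible once $\delta_0$ is small.
\end{proof}

\subsection{Stability}
Compare \cite{SX2,CDS} for the following statement.

\begin{proposition}\label{prop:stable}
Suppose that $\lambda[M]<1.9$ and that the flow of $M$ realizes a compression sequence. Then every flow starting $C^\infty$-close to $M$ realizes the same sequence.
\end{proposition}

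\begin{proof}
Let $M_i\to M$ smoothly. The flow $\bM$ of $M$ is unique \cite[Corollary 1.3]{SWX}, so the flows $\bM_i$ converge to it, smoothly away from its finitely many singular points. Shortly before a spherical singularity of $\bM$, the corresponding component of $\bM_i$ is convex, and it shrinks to one round point \cite{Hui}.

Let $p$ be a cylindrical singularity of $\bM$. By \ref{F:normal} and Lemma \ref{lem:graph}(i), the rescaled flow at $p$ is pinched at some large time $\tau_0$, with room to spare in all inequalities. If $p_i\to p$ are singular points of $\bM_i$, then the rescaled flow of $\bM_i$ based at $p_i$ is also pinched at $\tau_0$ for large $i$. By Proposition \ref{prop:pinch}, $\bM_i$ has at most one singular point near $p$, and it is nondegenerate with the same model.

There is at least one. By \cite[Theorem 1.1]{SWX}, in a small cube about $p$ the slices of $\bM$ change from $\bS^{n-k}\times\BB^k$ to $\BB^{n-k+1}\times\bS^{k-1}$, while their boundaries move smoothly. The same holds for $\bM_i$. A sphere $\bS^{n-k}\times\{\mathrm{pt}\}$ in the boundary is homologically nontrivial in the earlier slice and trivial in the later one. So $\bM_i$ is not smooth in between.

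Finally, by Proposition \ref{prop:pinch}(i), the cross-sections of $\bM_i$ at $p_i$ form an isotopy of compressing disks from time $\tau_0$ on. At time $\tau_0$ they are close to the cross-section of $\bM$.
\end{proof}

\section{Attaching a handle}\label{S:handle}

\subsection{The construction}
Let $M$ be a closed hypersurface and $1\leq k\leq n-1$. Let $D$ be an embedded $k$-disk that meets $M$ exactly along $\pr D$, and transversely. Color the components of $\R^{n+1}\setminus M$ alternately, and let $z$ be the signed distance to $M$ that is positive on the interior of $D$.

After an isotopy of $D$, we may assume that it consists of normal segments of $M$ near $\pr D$, and that it is an open piece of $\{0\}\times\R^k$ near an interior point, which we take to be the origin. Prolong the segments to $z=-z_0$, for a small $z_0>0$, to get a disk $\tilde D$. Let $r$ be the distance to $\tilde D$. On a thin tube $U$ of radius $3r_0$ about $\tilde D$, choose a smooth function $f$ such that:
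\begin{itemize}
\item $f=z$ where $|z|\leq z_0$, and $f>z_0$ elsewhere;
\item $\nabla f$ is tangent to $\tilde D$ along $\tilde D$, and vanishes there only at the origin;
\item $f=h-|y|^2$ near the origin, for a constant $h>z_0$.
\end{itemize}
We take $r_0$ small. Let $\chi$ be a cutoff function equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. For small $\eta>0$ put
\[
Z(r)=\chi(r)\big(\eta(1-r^{1-\eta})-\mu\log r\big),\qquad\mu=e^{-1/\eta^2},
\]
and define
\begin{equation}\label{eq:Meta}
M^\eta=(M\setminus U)\cup\{X\in U\setminus\tilde D:F(X)=0\},\qquad F=f-Z(r).
\end{equation}
On $(0,r_0]$ the function $Z$ decreases strictly from $+\infty$. So $M^\eta$ is a smooth closed hypersurface, obtained from $M$ by attaching a handle with core $D$. The handle has radius $Z^{-1}(f)$, and is thinnest at the origin. As $\eta\to0$, $M^\eta\to M$ smoothly away from $D$.

For $r\leq r_0$ write
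\[
w=-Z'=w_1+w_2,\qquad w_1=\eta(1-\eta)r^{-\eta},\qquad w_2=\mu/r .
\]
Then
\begin{equation}\label{eq:w}
rw\leq2\eta,\qquad|r^jw^{(j)}|\leq C_jw .
\end{equation}
Suppose that $\eta\to0$ and that $w(\sigma)$ stays bounded, where $\sigma=\sigma(\eta)\leq r_0$. Then $|\log\sigma|=o(\eta^{-2})$, and hence
\begin{equation}\label{eq:slow}
w_2(\sigma)\to0,\qquad Z(\sigma)\to0,\qquad w(s\sigma)-w(\sigma)\to0,
\end{equation}
locally smoothly in $s>0$ as long as $s\sigma\leq r_0$. In particular, for small $\eta$, at each point of $M^\eta\cap\{r\leq r_0\}$ either $f=z$ or $w\geq1$. We have $\nabla F=\nabla f+w\nabla r$ and $\langle\nabla f,\nabla r\rangle=O(r)$. So on $M^\eta\cap\{r\leq r_0\}$,
\begin{equation}\label{eq:F}
|\nabla F|\geq c(1+w),\quad|\nabla^2F|\leq C(1+w)/r,\quad\langle\nabla F,\nabla f+\nabla r\rangle\geq c|\nabla F| .
\end{equation}

\begin{lemma}\label{lem:blowup}
The hypersurfaces $M^\eta$ have uniformly bounded area ratios, and converge to $M$ as measures. If $\eta_i,\sigma_i\to0$ and $X_i\in\R^{n+1}$, then a subsequence of $\sigma_i^{-1}(M^{\eta_i}-X_i)$ converges as measures to one of the following, with multiplicity one and up to a rigid motion:
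\begin{enumerate}[label={\normalfont(\alph*)}]
\item the empty set or a hyperplane;
\item a cone $\{y_1=-\kappa|x|\}$, with $0<\kappa<\infty$;
\item a dilation of $\cC_{n,k}$.
\end{enumerate}
In case (c), $\dist(X_i,D)=O(\sigma_i)$ and $w(\sigma_i)\to\infty$.
\end{lemma}

\begin{proof}
Apply the divergence theorem on $\{F<0\}$ to the field $\phi\,(\nabla f+\nabla r)$, where $\phi\geq0$ is a cutoff function supported in $U\cap\{r<r_0,\ f>-z_0\}$. By \eqref{eq:F},
\[
\int_{M^\eta}\phi\leq C\int_{\R^{n+1}}\big(|\nabla\phi|+\phi/r\big).
\]
The disk has codimension $n-k+1\geq2$, so $1/r$ is locally integrable and $\tilde D$ contributes no boundary term. For a ball $B$ of small radius $\sigma$ and $0<\beta\leq1$, we get
\begin{equation}\label{eq:area}
|M^\eta\cap B|\leq C\sigma^n,\qquad|M^\eta\cap B\cap\{r\leq\beta\sigma\}|\leq C\beta\sigma^n .
\end{equation}
This proves the first sentence.

If $\dist(X_i,D)/\sigma_i\to\infty$, then \eqref{eq:F} and the smooth convergence away from $D$ give (a). Otherwise we may assume $X_i\in D$. By \eqref{eq:area}, it is enough to find the limit where $s=r/\sigma_i$ is positive. In rescaled coordinates the equation $F=0$ reads
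\[
\frac{f-f(X_i)}{\sigma_i}+\int_1^sw(\sigma_is')\,ds'=\frac{Z(\sigma_i)-f(X_i)}{\sigma_i}.
\]
The first term converges smoothly to a linear function of the coordinates along $D$.

Suppose that $w(\sigma_i)$ has a finite limit $\kappa$. If the right side is unbounded, the limit is empty along a subsequence. If it is bounded, then $f(X_i)\to0$ by \eqref{eq:slow}, so the linear function has gradient of length one. By \eqref{eq:slow} again, we obtain (b), or a hyperplane when $\kappa=0$.

Suppose that $w(\sigma_i)\to\infty$, and divide the equation by $w(\sigma_i)$. The left side subconverges smoothly to a function of $s$ with positive derivative. We obtain (c) or the empty set.
\end{proof}

\subsection{Entropy and convexity}

\begin{lemma}\label{lem:entropy}
We have $\limsup_{\eta\to0}\lambda[M^\eta]\leq\max\{\lambda[M],\lambda[\bS^{n-k}]\}$.
\end{lemma}

\begin{proof}
Choose centers and scales that almost attain $\lambda[M^\eta]$. If the scales stay away from zero, use the convergence $M^\eta\to M$. Otherwise use Lemma \ref{lem:blowup}. In both cases the area ratio bound controls the Gaussian tails. The cone in (b) is the product of $\R^{k-1}$ with the cone over a round $(n-k)$-sphere. Its entropy is at most $\lambda[\bS^{n-k}]$ by Lemma \ref{lem:cone}.
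\end{proof}

\begin{lemma}\label{lem:convex}
Suppose that $M=\pr\Omega$ is strictly $p$-convex, with $k<p\leq n$, and that the interior of $D$ lies outside $\Omega$. Then $M^\eta$ is strictly $p$-convex for small $\eta$.
\end{lemma}

\begin{proof}
Only the region $r\leq r_0$ needs attention. There we must show that $\tr_E\nabla^2F>0$ for all $p$-planes $E$ orthogonal to $\nu=\nabla F/|\nabla F|$. Let $\pi$ be the projection onto the normal space of $\tilde D$ at the nearest point, and let $\xi=\langle\nu,\nabla r\rangle^2$. Since $\pi\nabla f=O(r)$, we have $|\pi\nu|^2=\xi+O(r^2)$. Also $\tr_E(I-\pi)\leq\tr_{\nu^\perp}(I-\pi)=k-1+|\pi\nu|^2$. Hence
\[
\tr_E\pi\geq2-\xi-Cr^2,\qquad\tr_E(dr\otimes dr)\leq1-\xi .
\]
Now $\nabla^2r=(\pi-dr\otimes dr)/r+O(1)$ and $w'=-(\eta w_1+w_2)/r$. It follows that
\[
\tr_E\nabla^2F\geq\tr_E\nabla^2f+\frac{(1-\eta)w_1+\xi w_2}{r}-Cw .
\]
Consider any sequence of points and planes with $\eta\to0$. If $w\to0$, then by \eqref{eq:slow} the points approach $M$ and the planes become tangent to $M$. The first term then has a positive lower limit, and the last tends to zero. If $w\geq c>0$, then $r\to0$ by \eqref{eq:w}, and $\xi$ is bounded below. The right side then tends to $+\infty$.
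\end{proof}

\subsection{The handle breaks exactly once}

\begin{proposition}\label{prop:handle}
Suppose that $\lambda[M]<1.9$, and let $\bM^\eta$ be any flow starting from $M^\eta$. There is $t_*>0$ such that the following holds for small $\eta$.
\begin{enumerate}
\item $\bM^\eta(t_*)$ converges smoothly, as $\eta\to0$, to the time $t_*$ slice of the smooth flow of $M$.
\item $\bM^\eta$ has exactly one singular point in $[0,t_*]$. It is nondegenerate and modeled by $\cC_{n,k}$.
\item Shortly before the singularity, the pair (time slice, cross-section) is isotopic to the pair ($M^\eta$, cocore of the handle).
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:entropy}, these flows have entropy at most $1.9$. Take $t_*$ so small that the flow $\bM$ of $M$ is smooth on $[0,2t_*]$. Any limit of $\bM^\eta$ has initial measure $M$, so it is supported in $\bM$. No component is lost, because $M^\eta\to M$ smoothly away from $D$. Hence $\bM^\eta\to\bM$ smoothly on $(0,2t_*)$. This proves (i), and shows that the singular times in $[0,t_*]$ tend to zero.

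\emph{Step 1: there is a singular point.} Let $V=\{z\leq0\}$. Let $V^-=\{z\leq-z_0/2\}$, and let $V^+$ be a regular neighborhood of $V\cup D$. Then $\tilde D$ generates $H_k(V^+,V^-)\cong\mathbb Z$. By avoidance, for small $t_*$ and $\eta$, all slices up to time $t_*$ lie in the interior of $V^+\setminus V^-$. If the flow were smooth, it would extend to an isotopy supported there. The disk $\tilde D$ is disjoint from $M^\eta$, so this isotopy would carry it to a disk disjoint from $\bM^\eta(t_*)$. By (i), that slice is a small graph over $M$. So the disk would be trivial in $H_k(V^+,V^-)$, a contradiction.

\emph{Step 2: the initial slice as seen from a singular point.} Take any sequence $\eta\to0$ and singular points $(X_0,\sigma^2)$ of $\bM^\eta$ with $\sigma^2\leq t_*$. We suppress the index of the sequence and pass freely to subsequences. We know that $\sigma\to0$. Translate by $X_0$ and rescale by $\sigma^{-1}$. The limit flow starts from one of the models of Lemma \ref{lem:blowup}, and has density greater than one at the origin at time $1$. The models (a) and (b) are empty or entire Lipschitz graphs, whose flows have no such point. So the model is (c), with radius $\varrho$ and with axis through the origin.

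Let $Y\in D$ be the point nearest to $X_0$, and put
\[
r_Y=Z^{-1}(f(Y)),\qquad W=w(r_Y),\qquad\zeta=(X_0-Y)/\sigma .
\]
We have just shown that $\zeta\to0$, $r_Y/\sigma\to\varrho$ and $W\to\infty$. By \eqref{eq:w}, $\sigma W\to0$. Define
\[
a=\Big|\frac{r_Y}\sigma-\varrho\Big|+|\zeta|+\frac{|\nabla f(Y)|+\sigma}{W}.
\]
Then $a\to0$. Also $a\geq\sigma^2$, so $\sigma|\log a|\to0$.

Let $\cM$ be the rescaled flow based at the singular point, with time shifted so that $\cM(0)=\sigma^{-1}(M^\eta-X_0)$. Use coordinates $(x,y)$ with the $y$-plane parallel to $T_YD$. On $Q_{|\log a|}$,
\[
r/\sigma=|x+\zeta|+O(\sigma|X|^2),\qquad f=f(Y)+\sigma\langle\nabla f(Y),y\rangle+O(\sigma^2(1+|X|^2)).
\]
By \eqref{eq:w},
\[
Z^{-1}(f(Y)+v)=r_Y-\frac vW+O\Big(\frac{v^2}{r_YW^2}\Big)\qquad\text{for }|v|\leq c\,r_YW,
\]
with the corresponding bounds on derivatives. On $Q_{|\log a|}$ we have $|f-f(Y)|=o(r_YW)$. So in this cube $\cM(0)$, which is given by $r=Z^{-1}(f)$, is the graph of
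\begin{equation}\label{eq:initial}
u=\Big(\frac{r_Y}\sigma-\varrho\Big)-\frac{\langle\zeta,\theta\rangle}\varrho-\frac{\langle\nabla f(Y),y\rangle}W+\mathcal E,\qquad
\mathcal E=O\big((a^2+\sigma)(1+|y|^4)\big).
\end{equation}
If $Y\to0$, then $D$ is flat and $f=h-|y|^2$ in the relevant region, and more precisely
\begin{equation}\label{eq:center}
\mathcal E=\frac\sigma W|y|^2+O\big(a^2(1+|y|^4)\big).
\end{equation}
These error bounds hold with five derivatives.

\emph{Step 3: no singularity forms away from the origin.} Suppose that $Y$ stays away from the origin. Then $|\nabla f(Y)|\geq c$, so $a\geq c/W$ and $\sigma=o(a)$. By \eqref{eq:initial}, $\cM(0)$ is $a^{0.99}$-cylindrical and $\|\mathcal E\|=o(a)$. The first three terms of \eqref{eq:initial} are unstable modes, with total norm at least $ca$. But Lemma \ref{lem:key} bounds the unstable part of $u$ by $Ca^{1.9}$. This is a contradiction.

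\emph{Step 4: the singularity near the origin.} So $Y\to0$, and \eqref{eq:center} holds. Again $\cM(0)$ is $a^{0.99}$-cylindrical. Put $a'=\sigma/W$ and write $a'|y|^2=q_{a'I}+2ka'$. Lemma \ref{lem:key} now gives
\begin{equation}\label{eq:centered}
\Big|\frac{r_Y}\sigma-\varrho+2ka'\Big|+|\zeta|+\frac{|\nabla f(Y)|}W=o(a).
\end{equation}
Hence $a\leq Ca'$ and $\|u-q_{a'I}\|=o(a')$. The $C^5$ norm of $u$ on $Q_{|\log a|}$ is at most $Ca|\log a|^4$. So $\cM(0)$ is pinched. By Proposition \ref{prop:pinch}, the singularity is nondegenerate and modeled by $\cC_{n,k}$. Its cross-sections form an isotopy of compressing disks for all $\tau\geq0$, starting from a cocore of the handle.

Finally $|\nabla f(Y)|=2|Y|$, so \eqref{eq:centered} gives $|Y|=o(\sigma)$. Hence $f(Y)=h-o(\sigma^2)$, and $r_Y/Z^{-1}(h)\to1$. Thus every sequence of singular points satisfies
\[
\sigma=(1+o(1))\,Z^{-1}(h)/\varrho,\qquad|X_0|=o(\sigma).
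\]
Two singular points of the same flow are therefore at parabolic distance $o(\sigma)$. By Proposition \ref{prop:pinch}(iii) they coincide for small $\eta$. This proves (ii) and (iii).
\end{proof}

\section{Compressing a hypersurface to the empty set}\label{S:comp}

This section proves Theorem \ref{thm:main}\ref{m:exist}. It is independent of the preceding ones.

\subsection{Cubical complexes}
Consider a cubical grid in $\R^{n+1}$. Thicken its cells to the boxes of the standard handle decomposition. For a finite subcomplex $K$, let $H(K)$ be the union of the boxes of its cells. Let $N(K)$ be $H(K)$ with rounded corners. Concretely, $N(K)=\{\phi\geq\frac12\}$, where $\phi$ is the convolution of the characteristic function of $H(K)$ with a product kernel of small support. Near each point, this characteristic function is monotone in every coordinate, and so $\frac12$ is a regular value of $\phi$.

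Adding a $j$-cell to $K$ attaches a handle of index $j$ to $N(K)$. An elementary collapse or expansion removes or adds a cancelling pair of handles, so it changes $N(K)$ by an isotopy. We call the following operations \emph{moves}:
\begin{itemize}
\item an elementary collapse or expansion;
\item adding a cell of dimension at least $2$ whose proper faces lie in $K$;
\item removing a maximal cell of dimension at most $n-1$.
\end{itemize}
The second compresses $\pr N(K)$ along the core of the new handle. The third compresses it along the cocore of the removed handle. In both cases the disk has dimension at least $2$.

\begin{lemma}\label{lem:cubical}
Every smooth compact domain $\Omega\subset\R^{n+1}$ is isotopic to $N(K)$ for a subcomplex $K$ of a fine grid.
\end{lemma}

\begin{proof}
Let $K$ consist of the cells all of whose vertices lie in $\Omega$. Let $z$ be the signed distance to $\pr\Omega$, negative inside. Near each boundary point, $z$ increases strictly in one of the directions $\pm e_i$. For a fine grid, the characteristic function of $H(K)$, and hence $\phi$, is nonincreasing there in that direction. A partition of unity gives a vector field $V$ on a collar of $\pr\Omega$ with $Vz>0$ and $V\phi\leq0$. For small $\beta>0$, the level set $\{\phi-\beta z=\frac12\}$ is isotopic to $\pr N(K)$. It meets each flow line of $V$ once and transversely, so it is also isotopic to $\pr\Omega$.
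\end{proof}

\subsection{Removing a smallest piece}

\begin{proposition}\label{prop:moves}
Every finite subcomplex $K$ can be reduced to the empty complex by finitely many moves.
\end{proposition}

\begin{proof}
Write $\R^{n+1}=\R^2\times\R^{n-1}$. For each cell $\gamma$ of $\R^{n-1}$, let $K_\gamma\subset\R^2$ be the complex of cells $e$ with $e\times\gamma\in K$. If $\gamma$ is a face of $\gamma'$, then $K_{\gamma'}\subset K_\gamma$.

A \emph{piece over $\gamma$} is a component of $K_\gamma$, or a bounded component of $\R^2\setminus K_\gamma$. It is a union of open cells. Its \emph{holes} are the bounded components of its complement. Its \emph{size} is the number of cells in the piece and its holes together. The total number of pieces, over all $\gamma$, is finite, and it is zero only if $K$ is empty. We show how to lower it by moves.

Choose a piece $P$ of least size among all pieces over all cells. A hole of $P$ would contain a smaller piece, so $P$ has no holes. By minimality, any piece over any cell that is contained in $P$ equals $P$.

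\emph{Case 1: $P$ is a component of $K_\gamma$.} If $\gamma$ is a face of $\gamma'$, then $P\cap K_{\gamma'}$ is a union of pieces over $\gamma'$. So it is empty or equal to $P$. Replacing $\gamma$ by a cell of larger dimension if necessary, we may assume that it is empty for all $\gamma'\neq\gamma$. Then every cell of $K$ having a face $e\times\gamma$, with $e\subset P$, is again of this form.

A connected planar complex without holes collapses to a vertex $v$. Multiplying these collapses by $\gamma$ gives elementary collapses of $K$. After them, $v\times\gamma$ is a maximal cell of dimension at most $n-1$, and we remove it. The effect is to delete $P$ from $K_\gamma$ and to leave all other slices unchanged.

\emph{Case 2: $P$ is a bounded component of $\R^2\setminus K_\gamma$.} If $\gamma'$ is a face of $\gamma$, then $P\setminus K_{\gamma'}$ is a union of pieces over $\gamma'$. So it is empty or equal to $P$. Replacing $\gamma$ by a face if necessary, we may assume that $P\subset K_{\gamma'}$ for all proper faces $\gamma'$.

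The cells dual to those of $P$ form a connected planar complex without holes, which collapses to a vertex. Dually, $P$ can be added to $K_\gamma$ by elementary expansions, followed by the addition of one square. Multiplying by $\gamma$ gives elementary expansions of $K$, followed by the addition of a cell of dimension $2+\dim\gamma\geq2$. The effect is to add $P$ to $K_\gamma$ and to leave all other slices unchanged.

In both cases $P$ merges with the component that surrounds it, and no new piece appears. So the number of pieces drops.
\end{proof}

\section{Proof of Main Theorem}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A closed hypersurface is the boundary of a compact, possibly disconnected, domain. So item \ref{m:exist} follows from Lemma \ref{lem:cubical} and Proposition \ref{prop:moves}.

For the other items we may assume $\eps<0.1$, so that $\lambda[\bS^{n-k}]+\eps<1.9$. Let $(S_i,\Delta_i)_{i\leq l}$ be the given sequence. By descending induction on $i$, we construct a hypersurface $M_i$ isotopic to $S_i$ such that:
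\begin{itemize}
\item its flow realizes the part of the sequence that starts at $S_i$;
\item $\lambda[M_i]<\lambda[\bS^{n-k}]+\eps$;
\item in the situation of \ref{m:conv}, it is strictly $(k+1)$-convex.
\end{itemize}
We begin with $M_l=\emptyset$. Suppose that $M_i$ has been constructed, and let $k_i\leq k$ be the index of $\Delta_i$. Up to isotopy, $S_{i-1}$ is obtained from $S_i$ by attaching a $k_i$-handle with cocore $\Delta_i$. An isotopy from $S_i$ to $M_i$ carries the core to a disk $D$ attached to $M_i$. By uniqueness of tubular neighborhoods, attaching any sufficiently thin handle along $D$ gives a pair (hypersurface, cocore) isotopic to $(S_{i-1},\Delta_i)$. In the situation of \ref{m:conv}, the interior of $D$ lies outside the domain bounded by $M_i$.

If $k_i=0$, then $D$ is a point. Let $M_{i-1}$ be the union of $M_i$ with a small round sphere about it. The sphere vanishes before $M_i$ becomes singular, and does not affect its flow. As the radius tends to zero, a Gaussian at any scale sees at most one of the two parts. So the upper limit of the entropy is at most $\max\{\lambda[M_i],\lambda[\bS^n]\}$. All three properties follow.

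If $k_i\geq1$, let $M_{i-1}=(M_i)^\eta$ be given by \eqref{eq:Meta}, with $\eta$ small. Since $\lambda[\bS^{n-k_i}]\leq\lambda[\bS^{n-k}]$, the entropy bound follows from Lemma \ref{lem:entropy}. The convexity follows from Lemma \ref{lem:convex} with $p=k+1$. By Proposition \ref{prop:handle}, up to time $t_*$ the flow of $M_{i-1}$ has exactly one singularity. It is nondegenerate, and its cross-section corresponds to $\Delta_i$. At time $t_*$ the flow is as close as we like to the flow of $M_i$, which is still smooth. By Proposition \ref{prop:stable}, it goes on to realize the rest of the sequence.

The hypersurface $M'=M_0$ satisfies \ref{m:real}, \ref{m:ent} and \ref{m:conv}. One more application of Proposition \ref{prop:stable} gives \ref{m:stab}.
\end{proof}

\appendix
\section{The entropy of a cone}

\begin{lemma}\label{lem:cone}
Let $\Gamma$ be a closed $m$-dimensional submanifold of the unit sphere of $\R^N$, with $m\geq1$. Then the cone over $\Gamma$ has entropy at most $\lambda[\Gamma]$, where $\Gamma$ is viewed as a submanifold of $\R^N$.
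\end{lemma}

\begin{proof}
By scale invariance it is enough to bound, for each $P\in\R^N$,
\[
I=(2\pi)^{-(m+1)/2}\int_0^\infty\!\!\int_\Gamma\ell^me^{-|\ell\omega-P|^2/2}\,d\omega\,d\ell .
\]
Given $\ell>0$, define $q>0$ by $\ell^2=mq^2+|P|^2q^4$, and put $\sigma=\ell/q$. For unit vectors $\omega$, expanding the squares gives
\[
\ell^me^{-|\ell\omega-P|^2/2}=e^{-\psi/2}\,\sigma^me^{-|\sigma\omega-qP|^2/2},
\]
where $\psi=m(q^2-1-2\log q)+|P|^2(q^2-1)^2$. Put $\ell_0=\sqrt{m+|P|^2}$. Since $\log q\leq q-1$, the triangle inequality in $\R^2$ gives
\[
\psi\geq m(q-1)^2+|P|^2(q^2-1)^2\geq(\ell-\ell_0)^2 .
\]
Moreover, $(2\pi)^{-m/2}\int_\Gamma\sigma^me^{-|\sigma\omega-qP|^2/2}\,d\omega$ is a Gaussian area of $\sigma\Gamma$, so it is at most $\lambda[\Gamma]$. Hence
\[
I\leq\lambda[\Gamma]\,(2\pi)^{-1/2}\int_\R e^{-(\ell-\ell_0)^2/2}\,d\ell=\lambda[\Gamma].\qedhere
\]
\end{proof}

\end{document}
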